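\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{hypothesis}{Hypothesis}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\one}{\mathbf 1}
\newcommand{\step}[1]{\par\smallskip\noindent\textit{#1}}

\title{Weak uniqueness for degenerate SDEs without hypoellipticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the martingale problem for $\frac12\sum a_{ij}V_iV_j+\sum b_iV_i+V_0$, where the matrix $a$ is positive definite and $\alpha$-H\"older continuous and $b$ is locally bounded. No bracket or rank condition is imposed on the vector fields. If the $V_i$, $i\ge1$, are of class $C^\kappa$ and $V_0$ is of class $C^{\kappa-1}$, $\kappa\ge2$, we prove uniqueness in law when $\alpha\kappa>1$, and we show that it can fail when $\alpha\kappa<1$. For smooth vector fields every H\"older exponent is therefore sufficient, while a modulus of continuity weaker than all powers is not. The proof compares, on short time intervals, the iterated integrals of the martingales which drive two solutions.
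\end{abstract}

\section{Introduction}

This paper is about uniqueness in law for degenerate SDEs of the form
\begin{equation}\label{block}
dX_t=b(X_t,Y_t)\,dt+\sigma(X_t,Y_t)\,dW_t,\qquad dY_t=F(X_t,Y_t)\,dt,
\end{equation}
where $X_t\in\R^{d_0}$, $Y_t\in\R^{d-d_0}$, and $a=\sigma\sigma^*$ is positive definite but not Lipschitz continuous. More generally, we treat the martingale problem on $\R^d$ for
\begin{equation}\label{L}
\cL=\frac12\sum_{i,j=1}^{d_0}a_{ij}(z)V_iV_j+\sum_{i=1}^{d_0}b_i(z)V_i+V_0,
\end{equation}
where $V_0,\dots,V_{d_0}$ are vector fields. Equation \eqref{block} is the case $V_i=\partial_{x_i}$, $V_0=\langle F,\nabla_y\rangle$. We assume no relation between the vector fields. They may vanish, change rank, or commute in one region and generate $\R^d$ in another. In particular, the solution need not have a density.

Suppose that $a$ is $\alpha$-H\"older continuous, that $V_1,\dots,V_{d_0}$ have $\kappa\ge2$ derivatives and that $V_0$ has $\kappa-1$ derivatives. Our main result (Theorem \ref{main}) is that weak uniqueness holds if
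\[
\alpha\kappa>1 .
\]
Thus \emph{for arbitrary smooth vector fields, H\"older continuity of $a$ with any exponent gives weak uniqueness}. Theorem \ref{counter} shows that the threshold is sharp: whenever $\alpha\kappa<1$, uniqueness fails for an equation of the form \eqref{block} in $\R^3$. It also fails for a smooth $F$ and a Dini continuous $a$, in an example where H\"ormander's condition holds outside a hyperplane.

In the non-degenerate case, continuity of $a$ is sufficient by the theorem of Stroock and Varadhan \cite{SV79}. Priola \cite{P} extended that theorem to \eqref{block} with linear $F$ under the Kalman rank condition; see also Brunick \cite{Br}. Nonlinear chains were treated by Menozzi, first for H\"older and then for continuous $a$ \cite{M11,M18}. Rough drifts were added in \cite{Z,CM}. All these works assume a rank condition which makes a model operator hypoelliptic, and they use its regularizing properties. Hypoellipticity is likewise assumed in the $L^p$ and Schauder theory for \eqref{L} in \cite{BZ}, and in the recent Harnack inequality for kinetic equations with measurable coefficients \cite{HZ}. Theorem \ref{counter} shows that, for nonlinear $F$ and merely continuous $a$, some assumption of this kind is indispensable.

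Much less is known without hypoellipticity. Apart from It\^o's Lipschitz theory, there are results for coefficients with Sobolev or BV regularity, which concern almost every starting point or absolutely continuous laws \cite{Fi,LL}. The closest work is that of Kulik and Scheutzow \cite{KS}, who proved weak uniqueness for non-degenerate delay equations with $\alpha>1/2$ by a generalized coupling. If $F$ is Lipschitz continuous, then $Y$ in \eqref{block} is a Lipschitz functional of the past of $X$. The case $\kappa=2$ of our theorem for \eqref{block} should therefore be credited to their method. To our knowledge, no general result without a rank condition was available for $\alpha<1/2$, even for smooth $F$. For general vector fields we know of none for any $\alpha<1$. A different problem in a similar spirit, the non-degenerate stochastic heat equation with any H\"older exponent, was recently solved by Han \cite{Han}.

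The threshold has the following heuristic explanation. Over a time interval of length $\rho^2$, the increment of a solution is a function of finitely many iterated integrals of the driving martingale (its \emph{signature}), up to an error $\rho^{\kappa+1}$. If two solutions had the same signatures at each step, then $\rho^{-2}$ such errors, nearly uncorrelated, would leave them at distance $\rho^\kappa$. Their diffusion matrices would then differ by $\rho^{\alpha\kappa}$. Now the signature is hypoelliptic whatever the $V_i$ are. Hence making the two signatures agree costs only the square of $\rho^{\alpha\kappa}$ at each step, and the total cost $\rho^{2\alpha\kappa-2}$ vanishes in the limit if $\alpha\kappa>1$.

Several ingredients are borrowed. Trading distance for a change of measure is the idea of \cite{KS}. Lifting to a free nilpotent group goes back to Rothschild and Stein \cite{RS}, and diffusions are compared through their iterated integrals in \cite{LV}. We construct no coupling. Instead we propagate an inequality between exponential moments, by the doubling of variables and inf-convolutions of viscosity theory \cite{CIL}; its form recalls Maurey's property $(\tau)$ \cite{Ma}. The counterexample combines a periodic corrector with Peano's phenomenon, which also underlies the examples in \cite{CM}.

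Section 2 contains the definitions and the main statements. Section 3 proves a quantitative uniqueness theorem under global bounds on the coefficients. Section 4 removes these bounds by localization and constructs the counterexamples. An integration by parts formula is proved in the Appendix.

\paragraph{Basic assumptions.}
Write $q>0$ as $q=k+\beta$, with $k\ge0$ an integer and $\beta\in(0,1]$. We denote by $\Lip^q$ the space of functions which are bounded together with their derivatives up to order $k$, and whose derivatives of order $k$ are $\beta$-H\"older continuous. Thus $\Lip^1$ consists of the bounded Lipschitz functions, and $C^q\subset\Lip^q_{\rm loc}$ for integer $q$.

\begin{hypothesis}\label{h1}
There are real numbers $\kappa\ge2$ and $\alpha\in(0,1]$ such that:

(i) $V_1,\dots,V_{d_0}\in\Lip^\kappa_{\rm loc}$ and $V_0\in\Lip^{\kappa-1}_{\rm loc}$;

(ii) $a\in\Lip^\alpha_{\rm loc}$, and $a(z)$ is symmetric and positive definite for every $z$;

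(iii) $b$ is a Borel function, bounded on bounded sets.
\end{hypothesis}

\begin{hypothesis}\label{h2}
There is a positive $\phi\in C^2(\R^d)$, tending to infinity at infinity, such that $\cL\phi\le C\phi$ for some constant $C$.
\end{hypothesis}

Time-dependent coefficients are included by taking $t$ as one of the coordinates.

\paragraph{An example.}
Consider in $\R^2$
\[
dX_t=(\mathrm{sign}\,Y_t-X_t^3)\,dt+\sigma(X_t,Y_t)\,dW_t,\qquad dY_t=g(X_t)\,dt,
\]
with $\sigma$ positive, bounded and H\"older continuous, and $g$ smooth with compact support. Here $Y$ is a weighted occupation time of $X$, and H\"ormander's condition fails outside the support of $g$. Taking $\phi=1+x^2+y^2$, we obtain well-posedness for every H\"older exponent of $\sigma$. If $g$ is only $C^k$, $k\ge1$, any exponent above $1/(k+1)$ is enough.

\paragraph{Notations.}
Vector fields are identified with first order operators, which act componentwise on vector-valued functions. If $\id$ is the identity map of $\R^d$, then $V_j\,\id=V_j$ and $V_iV_j\,\id=(V_i\cdot\nabla)V_j$. The identity matrix is $I$. Sums over $i,j$ run from $1$ to $d_0$. For $\alpha\le1$, $\|\varphi\|_\alpha$ is the sum of the supremum norm and the $\alpha$-H\"older seminorm. The nearest point projection onto the closed ball of centre $0$ and radius $r$ is $\pi_r$.

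For a random variable $U$ we write $U=O_L(\varepsilon)$ if $\|U\|_{L^p}\le C_p\,\varepsilon$ for every $p<\infty$. For a process indexed by $s\in[0,1]$, the constants $C_p$ must not depend on $s$.

\section{Definitions and main results}

Let $Z$ be the canonical process on $C([0,\infty);\R^d)$. A \emph{solution of the martingale problem for $\cL$ starting at $z$} is a probability measure under which $Z_0=z$ and $f(Z_t)-\int_0^t\cL f(Z_s)\,ds$ is a martingale for all $f\in C^2_c(\R^d)$. We denote by $\cS(z)$ the set of such solutions. The problem is \emph{well-posed} if every $\cS(z)$ has exactly one element. Existence and uniqueness then hold for every initial law \cite[Section A.2]{P}.

By \cite[Section IV.2]{IW}, the elements of $\cS(z)$ are the laws of the weak solutions of
\begin{equation}\label{sde}
dZ_t=\sum_iV_i(Z_t)\big(dM^i_t+b_i(Z_t)\,dt\big)+\Big(V_0+\frac12\sum_{i,j}a_{ij}V_iV_j\,\id\Big)(Z_t)\,dt,\qquad Z_0=z,
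\end{equation}
where $M_t=\int_0^ta(Z_s)^{1/2}\,dW_s$ and $W$ is a $d_0$-dimensional Wiener process.

\begin{theorem}\label{main}
Assume Hypothesis \ref{h1} with $\alpha\kappa>1$. Then, for every $z\in\R^d$, the martingale problem for $\cL$ has at most one solution starting at $z$. If Hypothesis \ref{h2} also holds, the problem is well-posed.
\end{theorem}

Taking $\kappa=q+1$ we obtain the following statement.

\begin{corollary}
In \eqref{block}, let $b$ be Borel and locally bounded, let $\sigma\sigma^*$ be positive definite and locally $\alpha$-H\"older continuous, and let $F\in\Lip^q_{\rm loc}$ with $q\ge1$. If $\alpha>1/(q+1)$, then uniqueness in law holds for every starting point. If $F$ is smooth, it holds for every $\alpha>0$.
\end{corollary}

The next theorem goes in the opposite direction.

\begin{theorem}\label{counter}
Let $\omega:[0,\infty)\to[0,\infty)$ be continuous, increasing and concave, with $\omega(0)=0$ and
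\[
\alpha_*:=\limsup_{r\downarrow0}\frac{\log\omega(r)}{\log r}<\frac12 .
\]
There exist $a:\R^3\to[\frac12,\frac32]$ and $F:\R^2\to\R$ such that:

(i) $|a(z)-a(z')|\le C\omega(|z-z'|)$ for all $z,z'$;

(ii) $F\in\Lip^{\kappa-1}$ for every $\kappa\ge2$ with $\alpha_*\kappa<1$;

(iii) on $\{t\ne0\}$ the fields $\partial_x$ and $\partial_t+F(t,x)\partial_y$ are smooth and satisfy H\"ormander's condition;

(iv) the martingale problem for $\frac12a(t,x,y)\,\partial_x^2+\partial_t+F(t,x)\,\partial_y$ has two different solutions starting at the origin.
\end{theorem}

The choice $\omega(r)=r^\alpha$ gives non-uniqueness for every pair $(\alpha,\kappa)$ with $\kappa\ge2$ and $\alpha\kappa<1$. If $\alpha_*=0$, for instance if $\omega(r)=\exp(-|\log r|^{1/2})$ near $0$, then $F$ is smooth with bounded derivatives of all orders. We do not treat the borderline $\alpha\kappa=1$.

\begin{remark}
The restriction $\kappa\ge2$ is needed because of Peano's example for $\dot z=V_0(z)$. It is also important that $a$ multiplies the products $V_iV_j$, and not only their principal parts. Indeed, consider
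\[
dX=\sqrt a\,dW,\qquad dY=X\,dX+\tfrac12\,dt,\qquad a=1-\tfrac12\big(|y-x^2/2|^\alpha\wedge1\big).
\]
Then $U=Y-X^2/2$ solves $\dot U=\frac14(|U|^\alpha\wedge1)$, so uniqueness fails for every $\alpha<1$.
\end{remark}

\section{The martingale problem under global hypotheses}

Throughout this section we assume that $\alpha\kappa>1$ and that, for some $\nu>0$,
\begin{equation}\label{global}
b=0,\qquad V_1,\dots,V_{d_0}\in\Lip^\kappa,\qquad V_0\in\Lip^{\kappa-1},\qquad a\in\Lip^\alpha,\qquad a\ge\nu I .
\end{equation}

\begin{theorem}\label{quant}
Under these assumptions the martingale problem for $\cL$ is well-posed. Moreover, there is $\theta=\theta(\alpha,\kappa)>0$ such that, for $t\le T$, $P\in\cS(z)$, $P'\in\cS(z')$ and $f\in\Lip^1$,
\begin{equation}\label{holder}
|E^Pf(Z_t)-E^{P'}f(Z_t)|\le C_T\|f\|_1\,|z-z'|^\theta .
\end{equation}
\end{theorem}

Since $\alpha\kappa>1$, we can fix $\eta$ and $\gamma$ such that
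\begin{equation}\label{param}
0<\eta<\alpha/4,\qquad \gamma:=(1+4\eta)/\alpha\le\kappa-\eta .
\end{equation}
The parameter $\rho\in(0,1)$ will tend to zero, and $h=\rho^2$ is the time step. Constants, including those in $O_L$, depend only on $d,d_0,\alpha,\kappa,\eta,\nu$ and the norms in \eqref{global}. In particular they depend neither on $\rho$ nor on the solutions considered.

\subsection{Signatures and a Taylor expansion}

Let $N$ be the integer with $\kappa\le N<\kappa+1$. Consider words $w=w_1\cdots w_n$ in the letters $0,1,\dots,d_0$. The weight $|w|$ is the length of $w$, with the letter $0$ counted twice. We put $V_w=V_{w_1}\cdots V_{w_n}$. Let $\T$ be the Euclidean space with orthonormal basis $(e_w)_{|w|\le N}$, and write its elements as $x=\sum x_we_w$. It is an algebra with unit $\one=e_\emptyset$ under the product $e_we_v=e_{wv}$, where $e_{wv}=0$ if $|wv|>N$. We have $|xy|\le C|x||y|$.

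Let $(m_s)_{0\le s\le1}$ be a continuous martingale in $\R^{d_0}$ with $m_0=0$, $d\langle m^i,m^j\rangle_s=a^{ij}_s\,ds$ and $|a_s|\le C$. Its \emph{signature} is the $\T$-valued process defined by
\begin{equation}\label{sig}
d\xi_s=\sum_i\xi_se_i\,dm^i_s+\xi_s\Big(e_0+\frac12\sum_{i,j}a^{ij}_se_ie_j\Big)ds,\qquad \xi_0=\one .
\end{equation}
The coordinates of $\xi$ are the iterated Stratonovich integrals of $(s,m_s)$. In particular $(\xi_s)_\emptyset=1$ and $(\xi_s)_i=m^i_s$ for $i\ge1$. The system is triangular, so $\xi_s=O_L(1)$ by the Burkholder--Davis--Gundy (BDG) inequality.

Given a weak solution of \eqref{sde} starting at $z$, we set
\begin{equation}\label{rescale}
\bar Z_s=Z_{hs},\qquad m_s=\rho^{-1}M_{hs},\qquad a_s=a(\bar Z_s),\qquad 0\le s\le1,
\end{equation}
and let $\xi$ be the signature of $m$. For $g\in C^2$, It\^o's formula reads
\begin{equation}\label{ito}
g(\bar Z_s)=g(z)+\rho\sum_i\int_0^sV_ig(\bar Z_r)\,dm^i_r+\rho^2\int_0^s\Big(V_0g+\frac12\sum_{i,j}a^{ij}_rV_iV_jg\Big)(\bar Z_r)\,dr .
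\end{equation}
The next lemma is the usual stochastic Taylor formula, under limited regularity.

\begin{lemma}\label{taylor}
Let $0<q\le\kappa$ and $g\in\Lip^q$, or let $q=\kappa+1$ and $g=\id$. Put
\[
\Lambda^q_g(x)=\sum_{|w|<q}\rho^{|w|}\,V_wg(z)\,x_w .
\]
Then $g(\bar Z_s)=\Lambda_g^q(\xi_s)+O_L(\rho^q)$. In the first case the constants also depend on the norm of $g$.
\end{lemma}

\begin{proof}
We have $\bar Z_s-z=O_L(\rho)$, and hence $\bar Z_s-z=\rho\sum_iV_i(z)m^i_s+O_L(\rho^2)$. For $q\le2$ the claim follows from these two facts and Taylor's formula for $g$.

For $q>2$ we use induction on $\lceil q\rceil$. If $u$ is a word of weight $1$ or $2$, then $V_ug\in\Lip^{q-|u|}$ and
\begin{equation}\label{shift}
\Lambda^q_g(xe_u)=\rho^{|u|}\Lambda^{q-|u|}_{V_ug}(x).
\end{equation}
Apply the linear map $\Lambda^q_g$ to \eqref{sig} and subtract the result from \eqref{ito}. By \eqref{shift} and the induction hypothesis, the integrands in $dm^i$ are $\rho\,O_L(\rho^{q-1})$ and the integrand in $dr$ is $\rho^2O_L(\rho^{q-2})$. The BDG inequality concludes the proof.
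\end{proof}

The top coefficients of $\Lambda^{\kappa+1}_\id$ need not be Lipschitz continuous in $z$, so we smooth them. For $|w|<N$ put $c_w=V_w\,\id$; this is a Lipschitz function. For $|w|=N$ we have $V_w\,\id\in\Lip^\beta$ with $\beta=\kappa+1-N\in(0,1]$, and we let $c_w$ be its convolution with a standard mollifier of width $\rho$. Then $|c_w-V_w\,\id|\le C\rho^\beta$ and $|\nabla c_w|\le C\rho^{\beta-1}$. Define linear maps from $\T$ to $\R^d$ by
\begin{equation}\label{Phi}
\Psi_zx=\sum_{2\le|w|\le N}\rho^{|w|}c_w(z)\,x_w,\qquad \Phi_zx=x_\emptyset z+\rho\sum_ix_iV_i(z)+\Psi_zx .
\end{equation}
Since $N+\beta-1=\kappa\ge2$, the operator norms satisfy
\begin{equation}\label{Psi}
\|\Psi_z\|\le C\rho^2,\qquad\|\Psi_z-\Psi_{z'}\|\le C\rho^2|z-z'|,\qquad\|\Phi_z-\Lambda^{\kappa+1}_\id\|\le C\rho^{\kappa+1}.
\end{equation}
For a word $u$ of weight $2$, that is $u=0$ or $u=ij$, put
\[
\Gamma^z_u(x)=\rho^2(V_u\,\id)(\Phi_zx)-\Phi_z(xe_u).
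\]
Note that $\Phi_z(xe_u)=\Psi_z(xe_u)$ and that $V_u\,\id$ is Lipschitz continuous. Therefore
\begin{equation}\label{GamLip}
|\Gamma^z_u(x)-\Gamma^{z'}_u(x)|\le C\rho^2|z-z'|\,|x| .
\end{equation}

\begin{lemma}\label{rem}
Let $R_s=\bar Z_s-\Phi_z\xi_s$. Then $R_s=O_L(\rho^{\kappa+1})$, $\Gamma^z_u(\xi_s)=O_L(\rho^{\kappa+1})$ and
\begin{equation}\label{meanR}
ER_1=\int_0^1E\Big[\Gamma^z_0(\xi_s)+\frac12\sum_{i,j}a^{ij}_s\,\Gamma^z_{ij}(\xi_s)\Big]ds+O(\rho^{\kappa+3}).
\end{equation}
\end{lemma}

\begin{proof}
The first bound follows from Lemma \ref{taylor} and \eqref{Psi}. It implies
\begin{equation}\label{swap}
\rho^2(V_u\,\id)(\bar Z_s)=\rho^2(V_u\,\id)(\Phi_z\xi_s)+O_L(\rho^{\kappa+3}).
\end{equation}
Lemma \ref{taylor} with $g=V_u\,\id$ and $q=\kappa-1$, together with \eqref{shift} and \eqref{Psi}, shows that the left side of \eqref{swap} equals $\Phi_z(\xi_se_u)+O_L(\rho^{\kappa+1})$. This is the second bound. To get \eqref{meanR}, apply $\Phi_z$ to \eqref{sig}, subtract the result from \eqref{ito} with $g=\id$, take expectations and use \eqref{swap}.
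\end{proof}

\subsection{A comparison estimate for signatures}

Let $S$ be the signature of a standard Wiener process in $\R^{d_0}$. It is a Markov process with semigroup $P_t\varphi(x)=E\varphi(xS_t)$ and generator $X_0+\frac12\sum_iX_i^2$, where $X_k\varphi(x)=\langle\nabla\varphi(x),xe_k\rangle$. Let $\delta_r$ be the automorphism of $\T$ given by $\delta_re_w=r^{|w|}e_w$. By Brownian scaling, $S_t$ has the same law as $\delta_{\sqrt t}S_1$. The following consequence of Malliavin calculus is proved in the Appendix.

\begin{lemma}\label{ibp}
There are centred random variables $H_{ij}$, with finite moments of all orders, such that
\begin{equation}\label{K}
X_iX_jP_r\varphi(x)=K^{ij}_r\varphi(x):=r^{-1}E\big[\varphi(x\,\delta_{\sqrt r}S_1)\,H_{ij}\big]
\end{equation}
for all $r>0$, $x\in\T$ and $\varphi\in C^\infty_b(\T)$.
\end{lemma}

The point of the next result is that the right side of \eqref{comp} contains $E|\varphi(\xi_t)|$. The norm of $\varphi$ appears only with a high power of $\rho$.

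\begin{proposition}\label{compare}
Let $m,m'$ be martingales as in \eqref{sig}, possibly on different probability spaces. Denote their covariance processes by $a_s,a'_s$ and their signatures by $\xi,\xi'$. Suppose that there is a matrix-valued function $A$ on $\T$ such that
\begin{equation}\label{hypA}
\|A-I\|_\alpha\le C\rho^{\alpha/2},\qquad a_s-A(\xi_s)=O_L(\rho^{1+4\eta}),\qquad a'_s-A(\xi'_s)=O_L(\rho^{1+4\eta}).
\end{equation}
If $\rho$ is small enough, then for all $t\in[0,1]$ and $\varphi\in\Lip^\alpha(\T)$,
\begin{equation}\label{comp}
|E\varphi(\xi_t)-E'\varphi(\xi'_t)|\le C\rho^{1+\eta}\big(E|\varphi(\xi_t)|+\rho^{\kappa+1}\|\varphi\|_\alpha\big).
\end{equation}
\end{proposition}

\begin{proof}
We measure test functions by
\[
\cN_t(\varphi)=P_t|\varphi|(\one)+\rho^{\kappa+1}\|\varphi\|_\alpha .
\]
Clearly $\cN_t(|\varphi|)\le\cN_t(\varphi)$ and $\cN_t(\psi\varphi)\le\|\psi\|_\alpha\,\cN_t(\varphi)$. Let $Q$ and $Q'$ be the smallest constants such that, for all $t\in[0,1]$ and $\varphi\in\Lip^\alpha$,
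\[
\max\big(|E\varphi(\xi_t)|,|E'\varphi(\xi'_t)|\big)\le Q\,\cN_t(\varphi),\qquad |E\varphi(\xi_t)-E'\varphi(\xi'_t)|\le Q'\cN_t(\varphi).
\]
Both are finite, since they do not exceed $2\rho^{-\kappa-1}$.

\step{Step 1. Bounds for $K^{ij}_r$.}
For $\varphi\in\Lip^\alpha$ and $0<r\le1$ we have
\begin{gather}
\|K^{ij}_r\varphi\|_\alpha\le Cr^{-1}\|\varphi\|_\alpha,\qquad |K^{ij}_r\varphi(x)|\le Cr^{\alpha/2-1}|x|^\alpha\|\varphi\|_\alpha,\label{K1}\\
|K^{ij}_r\varphi|\le r^{-1}\big(\rho^{-\eta}P_r|\varphi|+C\rho^{\kappa+1}\|\varphi\|_\infty\big).\label{K2}
\end{gather}
The first bound holds because right multiplication by $\delta_{\sqrt r}S_1$ has norm at most $C|S_1|$. For the second, use $EH_{ij}=0$ and $|\delta_{\sqrt r}S_1-\one|\le\sqrt r\,|S_1|$. For \eqref{K2}, split the expectation according to whether $|H_{ij}|\le\rho^{-\eta}$, and use a high moment of $H_{ij}$ on the complement. By the semigroup property, \eqref{K1} and \eqref{K2} give
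\begin{equation}\label{KN}
\cN_{t-r}(K^{ij}_r\varphi)\le C\rho^{-\eta}r^{-1}\cN_t(\varphi),\qquad0<r\le t .
\end{equation}

\step{Step 2. Duhamel's formula.}
For $\varphi\in C_b^\infty$, It\^o's formula applied to $P_{t-s}\varphi(\xi_s)$ and Lemma \ref{ibp} yield
\begin{equation}\label{duh}
E\varphi(\xi_t)=P_t\varphi(\one)+\frac12\sum_{i,j}\int_0^tE\big[(a_{t-r}-I)^{ij}\,K^{ij}_r\varphi(\xi_{t-r})\big]\,dr .
\end{equation}
By mollification and the second bound in \eqref{K1}, this extends to $\varphi\in\Lip^\alpha$.

Let $r_0=t\wedge\rho^{2(\kappa+3)/\alpha}$. By \eqref{K1}, the integral over $(0,r_0)$ is at most $C\rho^{\kappa+3}\|\varphi\|_\alpha\le C\rho^2\cN_t(\varphi)$ in absolute value. For $r>r_0$ we replace $a_{t-r}$ by $A(\xi_{t-r})$. Let $\varepsilon_s=|a_s-A(\xi_s)|$. By \eqref{hypA}, $E[\varepsilon_s;\,\varepsilon_s>\rho^{1+3\eta}]\le C\rho^{\kappa+3}$. Hence, by the definition of $Q$ and \eqref{KN},
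\begin{align*}
E\big[\varepsilon_{t-r}|K^{ij}_r\varphi(\xi_{t-r})|\big]&\le\rho^{1+3\eta}\,Q\,\cN_{t-r}(K^{ij}_r\varphi)+C\rho^{\kappa+3}r^{-1}\|\varphi\|_\alpha\\
&\le C(1+Q)\rho^{1+2\eta}r^{-1}\cN_t(\varphi).
\end{align*}
Put $\varphi_r=\frac12\sum_{i,j}(A-I)^{ij}K^{ij}_r\varphi$. Since $\int_{r_0}^tdr/r\le C|\log\rho|$, we obtain
\begin{equation}\label{duh2}
\Big|E\varphi(\xi_t)-P_t\varphi(\one)-\int_{r_0}^tE\varphi_r(\xi_{t-r})\,dr\Big|\le C(1+Q)\rho^{1+\eta}\cN_t(\varphi).
\end{equation}
The same holds for $\xi'$, with the same functions $\varphi_r$. Moreover, \eqref{hypA}, \eqref{KN} and $\eta<\alpha/4$ give
\begin{equation}\label{small}
\int_{r_0}^t\cN_{t-r}(\varphi_r)\,dr\le C\rho^{\alpha/2-\eta}|\log\rho|\,\cN_t(\varphi)\le C\rho^\eta\cN_t(\varphi).
\end{equation}

\step{Step 3. Conclusion.}
By \eqref{duh2} and \eqref{small},
\[
|E\varphi(\xi_t)-P_t\varphi(\one)|\le C(1+Q)\rho^\eta\cN_t(\varphi),
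\]
and likewise for $\xi'$. Thus $Q\le1+C(1+Q)\rho^\eta$. For small $\rho$ it follows that $Q\le2$, and that the right side of the last display is at most $\frac12\cN_t(\varphi)$. Applying this to $|\varphi|$, we get
\[
\cN_t(\varphi)\le2\big(E|\varphi(\xi_t)|+\rho^{\kappa+1}\|\varphi\|_\alpha\big).
\]
Finally, subtract the two versions of \eqref{duh2} and use \eqref{small}. This gives $Q'\le C\rho^\eta Q'+C\rho^{1+\eta}$. Hence $Q'\le C\rho^{1+\eta}$ for small $\rho$, and \eqref{comp} follows.
\end{proof}

\subsection{An estimate for one time step}

\begin{proposition}\label{onestep}
There are $C_1,\rho_1>0$ with the following property. Let $\rho\le\rho_1$, $h=\rho^2$ and $\rho^{-2\gamma}\le\lambda\le\rho^{\eta-2\kappa}$. Let $f,g:\R^d\to[-2,2]$ be Borel functions such that
\begin{equation}\label{fg}
g(y')\le f(y)+\lambda|y-y'|^2,\qquad y,y'\in\R^d .
\end{equation}
Then, for any weak solutions $Z,Z'$ of \eqref{sde} starting at $z,z'$,
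\begin{equation}\label{one}
-\log E'e^{-g(Z'_h)}\le\log Ee^{f(Z_h)}+\lambda(1+C_1h)|z-z'|^2+C_1h\rho^\eta .
\end{equation}
\end{proposition}

\begin{proof}
\step{Step 1. Reductions.}
By a translation we may assume that $z=0$. Let $c=a(0)^{1/2}$. Replacing $V_i$ by $\sum_jc_{ij}V_j$ ($i\ge1$), $a$ by $c^{-1}ac^{-1}$ and $M$ by $c^{-1}M$ leaves the equation unchanged, and changes the bounds in \eqref{global} by bounded factors. So we may assume that $a(0)=I$. Since \eqref{one} is trivial when $\lambda|z'|^2>4$, we may also assume that
\begin{equation}\label{near}
\lambda|z'|^2\le4,\qquad\text{and hence}\qquad|z'|\le2\rho^\gamma .
\end{equation}
We use the notation of \eqref{rescale} and Lemma \ref{rem}, with primes for the second solution. Put $\Phi=\Phi_0$, so that $\|\Phi\|\le C\rho$. For $x_\emptyset=1$ write
\[
\Phi_{z'}x=\Phi x+z'+D(x).
\]
By \eqref{Phi}, \eqref{Psi} and $E'm'_1=0$,
\begin{equation}\label{D}
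D(\xi'_s)=O_L(\rho|z'|),\qquad|E'D(\xi'_1)|\le Ch|z'| .
\end{equation}

\step{Step 2. Proposition \ref{compare} applies.}
Let $A(x)=a(\pi_{\sqrt\rho}\,\Phi x)$. Then $\|A-I\|_\alpha\le C\rho^{\alpha/2}$. We have $|y-\pi_{\sqrt\rho}\,y|\le|y|\,(|y|/\sqrt\rho)^k$ for every $k$, and $\Phi\xi_s,\Phi\xi'_s=O_L(\rho)$. So the projection changes $\Phi\xi_s$ and $\Phi\xi'_s$ by $O_L(\rho^\gamma)$. Moreover, by Lemma \ref{rem}, \eqref{near} and \eqref{D},
\[
\bar Z_s-\Phi\xi_s=R_s=O_L(\rho^\gamma),\qquad\bar Z'_s-\Phi\xi'_s=R'_s+z'+D(\xi'_s)=O_L(\rho^\gamma).
\]
Since $a$ is $\alpha$-H\"older continuous and $\alpha\gamma=1+4\eta$, condition \eqref{hypA} holds.

\step{Step 3. The remainders have almost the same mean.} We claim that
\begin{equation}\label{means}
|E'R'_1-ER_1|\le Ch\,(|z'|+\rho^\kappa).
\end{equation}
Consider the function
\[
\Xi=\pi_1\circ\Gamma^0_0+\frac12\sum_{i,j}A^{ij}\,(\pi_1\circ\Gamma^0_{ij}).
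\]
The maps $\Gamma^0_u$ are Lipschitz continuous on $\T$ with constant $C\rho^2$, so $\|\Xi\|_\alpha\le C$. By Lemma \ref{rem}, \eqref{GamLip} and the inequality $|y-\pi_1y|\le|y|^2$,
\[
\Gamma^{z'}_u(\xi'_s)-\pi_1\Gamma^0_u(\xi'_s)=O_L(\rho^{2\kappa+2}+\rho^2|z'|).
\]
Also $(a'_s-A(\xi'_s))^{ij}\,\Gamma^{z'}_{ij}(\xi'_s)=O_L(\rho^{\kappa+2})$. Thus \eqref{meanR} gives
\[
E'R'_1=\int_0^1E'\Xi(\xi'_s)\,ds+O(\rho^{\kappa+2}+\rho^2|z'|).
\]
In the same way, $ER_1=\int_0^1E\,\Xi(\xi_s)\,ds+O(\rho^{\kappa+2})$. Since $\Xi(\xi_s)=O_L(\rho^{\kappa+1})$, Proposition \ref{compare} applied to the components of $\Xi$ yields $|E\,\Xi(\xi_s)-E'\Xi(\xi'_s)|\le C\rho^{\kappa+2}$. This proves \eqref{means}.

\step{Step 4. A function of the signature lying between $g$ and $f$.}
Define
\[
\Theta(x)=\inf_{r\in\R^d}\big\{f(\Phi x+r)-2\lambda\langle z',r\rangle+3\lambda|r|^2\big\}.
\]
Completing the square, $\Theta(x)=\tilde f(\Phi x+z'/3)-\lambda|z'|^2/3$, where $\tilde f(y)=\inf_r\{f(y+r)+3\lambda|r|^2\}$. As $|f|\le2$, the function $\tilde f$ is bounded by $2$ and has Lipschitz constant at most $C\sqrt\lambda$. Consequently
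\begin{equation}\label{Theta}
\|\Theta\|_\alpha\le C(1+\rho\sqrt\lambda)\le C\rho^{1-\kappa}.
\end{equation}
Put $U=f(\bar Z_1)$ and $U'=g(\bar Z'_1)-\lambda|z'|^2$. The choice $r=R_1$ gives
\begin{equation}\label{up}
\Theta(\xi_1)\le U+J,\qquad J:=-2\lambda\langle z',R_1\rangle+3\lambda|R_1|^2 .
\end{equation}
Next, write $D=D(\xi'_1)$ and apply \eqref{fg} with $y'=\bar Z'_1$ and $y=\Phi\xi'_1+r$. Then $y'-y=z'+D+R'_1-r$, so that
\[
|y'-y|^2\le|z'|^2+2\langle z',D+R'_1-r\rangle+3\big(|D|^2+|R'_1|^2+|r|^2\big).
\]
Taking the infimum over $r$, we find
\begin{equation}\label{low}
U'\le\Theta(\xi'_1)+J',\qquad J':=2\lambda\langle z',D+R'_1\rangle+3\lambda\big(|D|^2+|R'_1|^2\big).
\end{equation}
Recall that $\lambda\rho^{2\kappa}\le\rho^\eta$ and $\lambda|z'|^2\le4$. By Lemma \ref{rem} and \eqref{D},
\begin{equation}\label{Jabs}
E|J|+E'|J'|\le C\rho\lambda(|z'|^2+\rho^{2\kappa})\le C\rho .
\end{equation}
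In the sum of the means, the linear terms gain a factor $\rho$ because of \eqref{means} and \eqref{D}:
\begin{equation}\label{Jmean}
EJ+E'J'\le Ch\lambda(|z'|^2+\rho^{2\kappa})\le Ch(\lambda|z'|^2+\rho^\eta).
\end{equation}

\step{Step 5. Conclusion.}
If $E'U'\le EU$, then \eqref{one} follows from Jensen's inequality. Suppose that $E'U'>EU$, and let $v,v'$ be the standard deviations of $U,U'$. Put $\Theta_\pm=(\Theta-EU)^\pm$. By \eqref{up} and \eqref{low},
\[
\Theta_+(\xi_1)\le|U-EU|+|J|,\qquad\Theta_-(\xi'_1)\le|U'-E'U'|+|J'| .
\]
Apply Proposition \ref{compare} to $\Theta_+$, and apply it to $\Theta_-$ with the roles of $\xi$ and $\xi'$ exchanged. With \eqref{Theta} and \eqref{Jabs} we obtain
\[
|E'\Theta(\xi'_1)-E\Theta(\xi_1)|\le C\rho^{1+\eta}(v+v'+\rho).
\]
Let $c_0=e^{-4}/4$. Combining the last bound with \eqref{up}, \eqref{low}, \eqref{Jmean} and Young's inequality,
\begin{equation}\label{Delta}
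E'U'-EU\le c_0(v^2+v'^2)+Ch(\lambda|z'|^2+\rho^\eta).
\end{equation}
Every random variable $G$ with $|G|\le2$ satisfies $\log Ee^G\ge EG+c_0\Var\,G$. Indeed, $e^x\ge1+x+2c_0x^2$ on $[-4,4]$, and $\log(1+x)\ge x/2$ on $[0,1]$. Hence
\[
\log Ee^{f(Z_h)}\ge EU+c_0v^2,\qquad-\log E'e^{-g(Z'_h)}\le E'U'+\lambda|z'|^2-c_0v'^2 .
\]
These two inequalities and \eqref{Delta} prove \eqref{one}.
\end{proof}

\subsection{Proof of Theorem \ref{quant}}

The coefficients of $\cL$ are bounded and continuous. Hence every $\cS(z)$ is non-empty. Moreover, if $z_k\to z$ and $P_k\in\cS(z_k)$, then $(P_k)$ is tight and its limit points belong to $\cS(z)$. We also recall that, under any solution, the conditional law of $Z_{h+\cdot}$ given the past up to time $h$ belongs almost surely to $\cS(Z_h)$. For these facts see \cite[Sections 6.1 and 6.2]{SV79}.

Fix $T>0$ and $f$ with $\|f\|_1\le1$. For $n\ge0$ define
\[
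f_n(z)=\inf_{P\in\cS(z)}\log E^Pe^{f(Z_{nh})},\qquad g_n(z)=\sup_{P\in\cS(z)}\big(-\log E^Pe^{-f(Z_{nh})}\big).
\]
These functions take values in $[-1,1]$. They are respectively lower and upper semicontinuous, and hence Borel. By conditioning at time $h$, every solution $P$ satisfies
\begin{equation}\label{dpp}
E^Pe^{f(Z_{(n+1)h})}\ge E^Pe^{f_n(Z_h)},\qquad E^Pe^{-f(Z_{(n+1)h})}\ge E^Pe^{-g_n(Z_h)} .
\end{equation}
Let $\lambda_n=\rho^{-2\gamma}(1+C_1h)^n$ and $k_n=\rho^{2\gamma}+C_1nh\rho^\eta$. By \eqref{param}, there is $\rho_T\in(0,\rho_1]$ such that $\lambda_n\le\rho^{\eta-2\kappa}$ and $k_n\le1$ whenever $\rho\le\rho_T$ and $nh\le T$. For such $\rho$ and $n$ we claim that
\begin{equation}\label{ind}
g_n(z')\le f_n(z)+\lambda_n|z-z'|^2+k_n,\qquad z,z'\in\R^d .
\end{equation}
For $n=0$ this holds because $f_0=g_0=f$ and $|z-z'|\le\lambda_0|z-z'|^2+\lambda_0^{-1}$. To pass from $n$ to $n+1$, apply Proposition \ref{onestep} to $f_n$ and $g_n-k_n$, use \eqref{dpp}, and optimize over the two solutions.

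Now let $P\in\cS(z)$, $P'\in\cS(z')$, $t\le T$ and $n=\lfloor t/h\rfloor$. Apply \eqref{ind} to $\varepsilon f$ in place of $f$, with $\varepsilon=\rho^{\eta/2}$. For $|G|\le1$ we have $\log Ee^{\varepsilon G}\le\varepsilon EG+\varepsilon^2$. Therefore
\[
E^{P'}f(Z_{nh})-E^Pf(Z_{nh})\le2\varepsilon+C_T\,\varepsilon^{-1}\big(\rho^\eta+\rho^{-2\gamma}|z-z'|^2\big).
\]
Under either measure $E|Z_t-Z_{nh}|\le C\rho$. Exchanging $P$ and $P'$ as well, we get
\[
|E^Pf(Z_t)-E^{P'}f(Z_t)|\le C_T\big(\rho^{\eta/2}+\rho^{-2\gamma-\eta/2}|z-z'|^2\big),\qquad0<\rho\le\rho_T .
\]
If $z=z'$, let $\rho\to0$. If $z\ne z'$ and $|z-z'|$ is small, choose $\rho$ with $\rho^{2\gamma+\eta}=|z-z'|^2$. In the remaining case \eqref{holder} is trivial. This proves \eqref{holder} with $\theta=\eta/(2\gamma+\eta)$.

In particular, for every $z$, all elements of $\cS(z)$ have the same one-dimensional marginals. By \cite[Theorem 6.2.3]{SV79}, they coincide. \qed

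\section{Proofs of Theorems \ref{main} and \ref{counter}}

\subsection{Proof of Theorem \ref{main}}

\step{Step 1. Bounded drifts.}
Assume \eqref{global}, except that $b$ is now a bounded Borel function. The operator with $b=0$, the same $a$, and the fields $V_i+\partial_{u_i}$ ($i\ge1$) and $V_0$ on $\R^d\times\R^{d_0}\ni(z,u)$ also satisfies \eqref{global}. By Theorem \ref{quant}, when $b=0$ the joint law of $(Z,M)$ in \eqref{sde} is unique.

Given a weak solution of \eqref{sde} with drift $b$ under a measure $P$, put $\tilde M=M+\int_0^\cdot b(Z_s)\,ds$. Fix $T>0$. By Girsanov's theorem there is an equivalent measure $\tilde P$ under which $(Z,\tilde M)$ solves the equation with $b=0$ on $[0,T]$, and
\[
\frac{dP}{d\tilde P}=\exp\Big(\int_0^T\langle(a^{-1}b)(Z_s),d\tilde M_s\rangle-\frac12\int_0^T\langle a^{-1}b,b\rangle(Z_s)\,ds\Big).
\]
This density is a functional of $(Z,\tilde M)$, so the law of $Z$ under $P$ is determined. The same formula produces a solution. Thus the problem is well-posed.

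\step{Step 2. Localization.}
Assume Hypothesis \ref{h1}. For $R>0$ choose $\psi\in C^\infty_c(\R^d)$ with $0\le\psi\le1$ and $\psi=1$ on $\{|z|\le R+1\}$. Replace $V_0,\dots,V_{d_0}$, $b$ and $a$ by $\psi V_0,\dots,\psi V_{d_0}$, $\psi b$ and $\psi a+(1-\psi)I$. There is no bracket condition to preserve, so Step 1 applies to the resulting operator. That operator equals $\cL$ on $\{|z|<R\}$. By \cite[Theorem 10.1.1]{SV79}, any two elements of $\cS(z)$ agree up to the exit time from this ball. Letting $R\to\infty$ gives uniqueness. Under Hypothesis \ref{h2}, existence follows from \cite[Theorem 10.2.1]{SV79}. \qed

\subsection{Proof of Theorem \ref{counter}}

\step{Step 1. The coefficients.}
Put
\[
t_n=1/n,\qquad I_n=[t_{n+1},t_n],\qquad\ell_n=2^{-n},\qquad\omega_n=\omega(\ell_n),\qquad r_n=\omega_n\,n^{-3}.
\]
Since $\alpha_*<1/2$, there is $n_0$ such that $\omega_n\le1/2$ and $\ell_n\le r_n\le n^{-3}\le|I_n|$ for $n\ge n_0$. Let $\chi\in C_c^\infty((0,1))$ satisfy $0\le\chi\le1$ and $\chi=1$ on $[\frac14,\frac34]$, and put $\chi_n(t)=\chi((t-t_{n+1})/|I_n|)$. On the real line $\pi_1(y)=\max(-1,\min(y,1))$. Define
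\begin{align*}
F(t,x)&=e^{-1/t^2}\sin x+\sum_{n\ge n_0}F_n(t,x),\qquad F_n(t,x)=\frac{\ell_n}{r_n}\,\chi_n(t)\sin\frac x{r_n},\\
a(t,x,y)&=1-\sum_{n\ge n_0}\omega_n\,\chi_n(t)\,\pi_1\Big(\frac y{\ell_n}\Big)\sin\frac x{r_n},
\end{align*}
where $e^{-1/t^2}=0$ at $t=0$.

The terms in the series for $a$ have disjoint supports, so $\frac12\le a\le\frac32$. The increment of the $n$-th term between $z$ and $z'$ is at most $C\omega_n\min(1,|z-z'|/\ell_n)$. By concavity this is at most $C\omega(|z-z'|)$, which proves (i).

The derivatives of $F_n$ of order $j$ are bounded by $C_j\ell_nr_n^{-1-j}$. Hence the norm of $F_n$ in $\Lip^{\kappa-1}$ is at most $C\ell_nr_n^{-\kappa}$. If $\alpha_*<\alpha<1/\kappa$, then for large $n$ this is at most $Cn^{3\kappa}2^{-n(1-\alpha\kappa)}$, which is summable. This proves (ii).

For $t\ne0$, the function $F(t,\cdot)$ is real analytic and not constant. So at each point one of the brackets $(\partial_x^jF)\,\partial_y$, $j\ge1$, does not vanish. This proves (iii).

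\step{Step 2. Amplification on $I_n$.}
The first coordinate of a solution grows at unit speed, and we use it as the time variable. Then $X$ is a martingale with $d\langle X\rangle_t=a\,dt$, and $dY_t=F(t,X_t)\,dt$. We claim that, for large $n$ and for any solution started no later than $t_{n+1}$, there is an event of probability at most $Cn^{-2}$ outside which
\begin{equation}\label{amp}
Y_{t_{n+1}}\ge2\ell_n\quad\Longrightarrow\quad Y_{t_n}\ge2\ell_{n-1}.
\end{equation}
The corrector $G=2r_n^2F_n$ satisfies $\frac12\partial_x^2G=-F_n$ and vanishes at $t=t_{n+1}$. Write $F_n=(1-a)F_n+aF_n$, and express the integral of $aF_n$ by It\^o's formula for $G(t,X_t)$. For $t\in I_n$ we obtain
\begin{equation}\label{Y}
Y_t=Y_{t_{n+1}}+n^3\ell_n\int_{t_{n+1}}^t\chi_n^2(s)\,\pi_1\Big(\frac{Y_s}{\ell_n}\Big)\sin^2\frac{X_s}{r_n}\,ds+B_t+\int_{t_{n+1}}^t\partial_xG(s,X_s)\,dX_s,
\end{equation}
where
\[
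B_t=-G(t,X_t)+\int_{t_{n+1}}^t\big(\partial_sG(s,X_s)+e^{-1/s^2}\sin X_s\big)\,ds .
\]
For large $n$ we have $|B_t|\le C\ell_nr_n+e^{-n^2}\le\ell_n/4$. Since $|\partial_xG|\le2\ell_n$, Doob's inequality shows that the stochastic integral stays in $[-\ell_n/4,\ell_n/4]$ on $I_n$, except on an event of probability at most $C|I_n|\le Cn^{-2}$.

Let $I'_n$ be the middle half of $I_n$, on which $\chi_n=1$. It\^o's formula for $-\frac12r_n^2\cos(2X_t/r_n)$ gives
\[
E\Big(\int_{I'_n}a\cos\frac{2X_s}{r_n}\,ds\Big)^2\le C(r_n^4+r_n^2|I'_n|).
\]
So the integral in brackets is at most $|I'_n|/4$, except on an event of probability at most $Cn^{-4}$. Outside that event,
\begin{equation}\label{sin}
\int_{I'_n}\sin^2\frac{X_s}{r_n}\,ds\ge\frac13\int_{I'_n}a\Big(1-\cos\frac{2X_s}{r_n}\Big)ds\ge\frac{|I'_n|}{12}.
\end{equation}
Suppose that neither exceptional event occurs and that $Y_{t_{n+1}}\ge2\ell_n$. As long as $Y\ge\ell_n$, the first integrand in \eqref{Y} is non-negative, and so $Y\ge\frac32\ell_n$. By continuity, $Y\ge\ell_n$ on the whole of $I_n$. Then \eqref{Y} and \eqref{sin} give $Y_{t_n}\ge n^3\ell_n|I_n|/24$. For large $n$ this exceeds $4\ell_n=2\ell_{n-1}$, which proves \eqref{amp}.

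\step{Step 3. Two solutions.}
Choose $n_1$ so large that Step 2 applies for $n\ge n_1$ and that the probabilities of the exceptional events, summed over $n\ge n_1$, are at most $1/4$. The coefficients are bounded and continuous, so for each $k\ge n_1$ there is a solution starting at $(t_{k+1},0,2\ell_k)$. By \eqref{amp}, it satisfies $Y_{t_{n_1}}\ge4\ell_{n_1}$ with probability at least $3/4$. These solutions are tight, and their starting points converge to the origin. Any limit point is a solution $P$ starting at the origin with
\[
P\big(Y_{t_{n_1}}\ge4\ell_{n_1}\big)\ge3/4 .
\]
Now $F(t,-x)=-F(t,x)$ and $a(t,-x,-y)=a(t,x,y)$. Hence the image of $P$ under $(t,x,y)\mapsto(t,-x,-y)$ is also a solution starting at the origin. Under it, $Y_{t_{n_1}}<0$ with probability at least $3/4$. The two solutions are different, and (iv) follows. \qed

\appendix
\section{Appendix: integration by parts for the Brownian signature}

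We prove Lemma \ref{ibp}. Formulas of this type are due to Kusuoka and Stroock \cite{KuS}. We use H\"ormander's theorem in Malliavin's form, as follows.

Consider a Stratonovich SDE in a Euclidean space, with smooth vector fields whose derivatives have polynomial growth. Suppose that the solution, the derivatives of the flow and the inverse of its Jacobian have all moments, locally uniformly in time. Suppose also that the diffusion fields and their iterated brackets with all the fields span the space at every point. Then the inverse of the Malliavin matrix of the solution at time $1$ has all moments \cite[Section 4]{Ha}. Furthermore, let $\zeta$ be a smooth Wiener functional whose Malliavin matrix has this property, and let $\mathcal D$ be a differential operator with polynomial coefficients. By \cite[Proposition 2.1.4]{Nu}, there is $H\in\bigcap_{p<\infty}L^p$ such that
\begin{equation}\label{mall}
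E\,\mathcal D\psi(\zeta)=E[\psi(\zeta)H]
\end{equation}
for all smooth $\psi$ whose derivatives have polynomial growth.

Let $\mathfrak h$ be the smallest subspace of $\T$ which contains $e_1,\dots,e_{d_0}$ and is stable under $u\mapsto e_ku-ue_k$ for $0\le k\le d_0$. It is an ideal in the nilpotent Lie algebra generated by $e_0,\dots,e_{d_0}$. Therefore $\mathbb H=\exp\mathfrak h$ is a Lie group, invariant under conjugation by $e^{te_0}$. We identify $\mathbb H$ with $\mathfrak h$ by means of the logarithm. The process $\zeta_t=e^{-te_0}S_t$ solves
\[
d\zeta_t=\sum_i\zeta_te_i\circ dW^i_t+(\zeta_te_0-e_0\zeta_t)\,dt,\qquad\zeta_0=\one .
\]
The vector fields in this equation are tangent to $\mathbb H$, and they are polynomial in the logarithmic coordinates.

For $u\in\mathfrak h$ consider the left invariant field $y\mapsto yu$. Its bracket with the $i$-th diffusion field is, up to sign, the left invariant field of $e_iu-ue_i$. Its bracket with the drift is, up to sign, that of $e_0u-ue_0$. So the bracket condition holds on $\mathbb H$, by the definition of $\mathfrak h$. The flow is $y\mapsto e^{-te_0}yS_t$. In logarithmic coordinates, the flow and its inverse are polynomials in $y$, $t$ and the entries of $S_t$. Hence the moment conditions hold, and $\log\zeta_1$ belongs to a finite sum of Wiener chaoses. Thus \eqref{mall} applies to $\zeta_1$.

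Let $u_i=e^{-e_0}e_i\,e^{e_0}\in\mathfrak h$. The formula
\[
\mathcal D_{ij}\psi(y)=\partial_s\partial_\tau\,\psi(e^{su_i}e^{\tau u_j}y)\big|_{s=\tau=0}
\]
defines a differential operator on $\mathbb H$ with polynomial coefficients. Let $H_{ij}$ be its weight in \eqref{mall}. Taking $\psi=1$ shows that $EH_{ij}=0$.

Finally, let $\varphi\in C^\infty_b(\T)$, $x\in\T$ and $r>0$, and put $\psi(y)=\varphi(x\,\delta_{\sqrt r}(e^{e_0}y))$. Since $\delta_{\sqrt r}$ is an automorphism,
\[
P_r\varphi(xe^{se_i}e^{\tau e_j})=E\,\psi\big(e^{su_i/\sqrt r}e^{\tau u_j/\sqrt r}\zeta_1\big).
\]
Differentiating in $s$ and $\tau$ at zero, we obtain
\[
X_iX_jP_r\varphi(x)=r^{-1}E\,\mathcal D_{ij}\psi(\zeta_1)=r^{-1}E\big[\varphi(x\,\delta_{\sqrt r}S_1)H_{ij}\big],
\]
which is \eqref{K}. \qed

\end{document}
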